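\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\G{{\rm G}} \def\K{{\rm K}} \def\H{{\rm H}} \def\U{{\rm U}}
\def\L{{\rm L}} \def\R{{\rm R}} \def\Z{{\rm Z}}
\def\C{\mathbb{C}} \def\O{\mathscr{O}} \def\W{\mathscr{W}} \def\B{\mathscr{B}}
\def\fg{\mathfrak{g}} \def\fk{\mathfrak{k}} \def\fp{\mathfrak{p}}
\def\fh{\mathfrak{h}} \def\fn{\mathfrak{n}} \def\fu{\mathfrak{u}} \def\fb{\mathfrak{b}}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\ad}{ad}
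\DeclareMathOperator{\Ind}{Ind} \DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym} \DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch} \DeclareMathOperator{\supp}{supp}

\title[Characters of unipotent representations]{Characters of unipotent representations on a compact Cartan subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be a connected real semisimple Lie group with finite centre and a compact Cartan subgroup $\H$. For every unipotent representation $\Pi$ of $\G$, we give a closed formula for the character $\Theta_\Pi$ on the regular points of $\H$. The formula is the same for all groups, linear or not, and for all nilpotent orbits. Its coefficients are branching multiplicities for the centralizers of $\mathfrak{sl}_2$-triples, and it involves $\Pi$ only through its infinitesimal character and its isotropy representations. We deduce a necessary and sufficient condition for $\Pi$ to be elliptic.
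\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent Closed character formulas are available for only a few classes of irreducible representations. The model is Weyl's formula for a compact connected group, and Harish-Chandra found its analogue for the discrete series. Both have the following shape. Let $\G$ be a connected real semisimple Lie group with finite centre, $\K$ a maximal compact subgroup, and assume that a maximal torus $\H$ of $\K$ is a Cartan subgroup of $\G$. Let $\W$ and $\W_\K$ be the complex and the compact Weyl groups, and $\Delta$ the Weyl denominator. The character of an irreducible admissible representation $\Pi$ with infinitesimal character $\lambda$ satisfies
\begin{equation}\label{Shape}
\Delta(t)\,\Theta_\Pi(t)=\sum_{\mu} m_\mu(\Pi)\sum_{w\in\W_\K}\varepsilon(w)\,t^{w\mu}\qquad (t\in\H^{\rm reg}).
\end{equation}
Here $\mu$ runs over the elements of $\W\lambda$ which are the Harish-Chandra parameter of an irreducible representation $E_\mu$ of a double cover of $\K$. The virtual representation $\sum m_\mu(\Pi)E_\mu$ is the Dirac index of $\Pi$, and the problem is to find the integers $m_\mu(\Pi)$.

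\noindent Enright \cite{ENR} solved it for unitary highest weight representations. Merino \cite{MER} gave another solution for those occurring in a dual pair with one compact member. His method belongs to a program begun by Przebinda \cite{PRZ}, one aim of which is to find the characters of \emph{unipotent} representations. These are the representations attached to nilpotent orbits, and they are expected to be the building blocks of the unitary dual. We use the definition of Losev, Mason-Brown and Matvieievskyi \cite{LMBM}: $\Pi$ is unipotent if its annihilator is the kernel of the map from the enveloping algebra to the canonical quantization of a cover of a nilpotent orbit. This includes all the special unipotent representations, and also the components of the metaplectic representation.

\noindent For complex groups, the special unipotent characters are given by a formula of Barbasch and Vogan \cite{BV}. For real linear groups, each single character can be obtained from the Kazhdan--Lusztig--Vogan algorithm, and the special unipotent packets satisfy endoscopic identities \cite{ABV}. Explicit values of the $m_\mu(\Pi)$ have been found family by family, see \cite{HPP,BP,DW}. The closest general results are the following two. Mehdi, Pand\v{z}i\'c, Vogan and Zierau \cite{MPVZ} expressed the \emph{dimension} of the Dirac index through the multiplicities in the associated cycle, for one particular complex orbit of certain groups. Davis and Mason-Brown \cite{DMB} described the $\K$-types of several classes of unipotent representations in terms of their orbits, as conjectured by Vogan \cite{VOG}.

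\noindent In this article, we determine $m_\mu(\Pi)$ for every unipotent representation. Let $\fg=\fk\oplus\fp$ be the complexified Cartan decomposition and $\overline\O$ the associated variety of the annihilator of $\Pi$. Let $\O_1,\ldots,\O_r$ be the $\K_\C$-orbits in $\O\cap\fp$. To $\O_i$ corresponds an $\mathfrak{sl}_2$-triple $(e_i,h_i,f_i)$, with centralizer $\R_i$ in $\K$, and an isotropy representation $\chi_i$ of $\R_i$. The pairs $(\O_i,\chi_i)$ are the data which the orbit method attaches to $\Pi$. Let $S^\pm$ be the half-spin modules of $\fp$, and $S^\pm_{h_i}\subseteq S^\pm$ the eigenspaces for the largest eigenvalue of $h_i$ on $S^+\oplus S^-$. Let $\fk_{\le-3}(h_i)$ be the sum of the eigenspaces of $\ad h_i$ in $\fk$ with eigenvalue at most $-3$. We form the finite-dimensional virtual representation of $\R_i$
\begin{equation}\label{Xi}
\Xi_i=\chi_i\otimes\left(S^+_{h_i}-S^-_{h_i}\right)\otimes\sum_j(-1)^j{\textstyle\bigwedge^j}\,\fk_{\le-3}(h_i).
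\end{equation}
Our main result is Theorem \ref{Main}: \emph{if $\Pi$ is unipotent, then}
\begin{equation}\label{MainIntro}
m_\mu(\Pi)=\sum_{i=1}^r\dim\Hom_{\R_i}(E_\mu,\Xi_i)\qquad(\mu\in\W\lambda).
\end{equation}
In other words, the Dirac index of $\Pi$ is the part of $\sum_i\Ind_{\R_i}^\K\Xi_i$ with parameters in $\W\lambda$. We also show that $\Theta_\Pi$ is non-zero on $\H$ exactly when this induced representation is non-zero (Corollary \ref{Elliptic}). We assume neither unitarity, nor any knowledge of the $\K$-types, nor any condition on the boundary of the orbits.

\noindent The isotropy representations do not see the boundary of $\O$, so \eqref{MainIntro} cannot hold for arbitrary representations. It holds here for the following reason. The integer $m_\mu(\Pi)$ is the multiplicity of the trivial representation in a virtual Harish-Chandra bimodule. For a unipotent ideal, this multiplicity can be read on the fibre of the bimodule at a point of $\O$. We compute that fibre as an index on compact homogeneous spaces of the centralizer of the triple. Three devices are borrowed. The passage between real forms by Zuckerman functors goes back to Enright and Wallach \cite{EW}. The evaluation of graded characters at the points $sz^h$ comes from Kazhdan and Lusztig \cite{KL}. The use of the equivariant $K$-theory of the nilpotent cone follows \cite{ACH,AV,MPVZ}.

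\noindent The paper is organized as follows. Section \ref{SecOrbits} recalls isotropy representations, and section \ref{SecIdeals} isolates the property of unipotent ideals that we need. The index computation is in section \ref{SecDirac} and the bimodule is built in section \ref{SecBimodule}. Section \ref{SecFormula} contains the character formula, and the appendix two examples. As in \cite{MER}, we only consider the compact Cartan subgroup; we do not obtain the values of $\Theta_\Pi$ on the other ones.

\section{Nilpotent orbits and isotropy representations}\label{SecOrbits}

\noindent We keep the groups $\H\subseteq\K\subseteq\G$ of the introduction, and denote by $\Z$ the centre of $\G$. Gothic letters denote complexified Lie algebras. Fix positive roots $\Phi^+=\Phi^+_\fk\sqcup\Phi^+_\fp$ of $\fh$ in $\fg$, with half-sums $\rho=\rho_\fk+\rho_\fp$. The representation $E_\mu$ has highest weight $\mu-\rho_\fk$. After replacing $\G$ by a double cover, we may assume that $S^\pm$ are representations of $\K$.

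\noindent Let $\G_\C$ be the adjoint group of $\fg$ and $\U$ its compact form containing $\Ad(\K)$. Its real Lie algebra is denoted by $\fu$, and $\sigma$ is the conjugation of $\fg$ with respect to $\fu$. The homomorphism $\Ad:\K\to\U$ has kernel $\Z$. We identify $\fg$ with $\fg^*$ by the Killing form.

\begin{nota}
A virtual representation of a compact group $C$ is identified with its character, extended holomorphically to $C_\C$. Products are tensor products, $A^*$ is the dual of $A$, and $\langle\cdot,\cdot\rangle_C$ is the multiplicity pairing. We put $\Lambda(V)=\sum_j(-1)^j\bigwedge^jV$, whose character is $g\mapsto\det(1-g\,|\,V)$. For a homomorphism $C\to C'$ with finite kernel, $\Ind_C^{C'}A$ is the formal sum $\sum_V\langle A,V\rangle_C\,V$ over the irreducible representations $V$ of $C'$.
\end{nota}

\noindent We write $S=S^+-S^-$, with signs chosen so that $S(t)=\prod_{\alpha\in\Phi^+_\fp}(t^{\alpha/2}-t^{-\alpha/2})$. The same product over $\Phi^+$ is $\Delta(t)$; it is defined on a finite cover of $\H$. For an admissible $(\fg,\K)$-module $\Pi$, we set
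\begin{equation}
m_\mu(\Pi)=\langle\Pi\otimes S,E_\mu\rangle_\K .
\end{equation}
If $\Pi$ has finite length and infinitesimal character $\lambda$, then $m_\mu(\Pi)=0$ for $\mu\notin\W\lambda$, and \eqref{Shape} holds \cite{AS77}.

\medskip

\noindent An $\mathfrak{sl}_2$-triple $(e,h,f)$, possibly zero, is called \emph{compact} if $\sigma(e)=-f$. It is called \emph{normal} if $e,f\in\fp$ and $h\in\fk$. We denote the $j$-eigenspace of $\ad h$ in $\fg,\fk,\fp$ by $\fg_j,\fk_j,\fp_j$, and the centralizer of $e$ by $\fg^e,\fk^e,\fp^e$. We use the following facts from \cite{KR,SEK}, where $\O$ is a nilpotent $\G_\C$-orbit.
\begin{itemize}
\item[(T1)] There is a compact triple $(e,h,f)$ with $e\in\O$ and $h\in\fh$. The compact triples with $e\in\O$ are conjugate under $\U$.
\item[(T2)] The set $\O\cap\fp$ is a finite union of $\K_\C$-orbits $\O_1,\ldots,\O_r$, each open in it. There are normal compact triples $(e_i,h_i,f_i)$ with $e_i\in\O_i$ and $h_i\in\fh$. Normal triples are $\K_\C$-conjugate as soon as their first elements, or their middle elements, are.
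\end{itemize}
Let $\R$ be the centralizer of $(e,h,f)$ in $\U$, and $\R_i$ that of $(e_i,h_i,f_i)$ in $\K$. By (T1) there are homomorphisms $\R_i\to\R$ with kernel $\Z$, well defined up to conjugation.

\medskip

\noindent We grade $\Sym(\fg)$ and $\Sym(\fp)$ by putting the generators in degree $2$. Let $F=\bigoplus F_n$ be a finitely generated graded $\K_\C$-equivariant $\Sym(\fp)$-module. We put
\begin{equation}
\ch_zF=\sum_nz^nF_n,\qquad P_F(g,z)=\det(1-z^2g\,|\,\fp)\,(\ch_zF)(g).
\end{equation}
Then $P_F$ is a Laurent polynomial in $z$ whose coefficients are virtual characters of $\K$. A pair $(g,z)$ acts on $F_n$ by $z^ng$.

\noindent Let $(e,h,f)$ be a normal compact triple such that $e\notin\supp F$ or $\K_\C e$ is open in $\supp F$. Let $J$ be the ideal of the closure of $\K_\C e$. For $0<z\le1$, put $z^h=\exp((\log z)h)$. If $k\in\K$ centralizes the triple, then $(kz^h,z)$ preserves the maximal ideal of $e$. We denote by $\chi_F(k,z)$ its trace on the finite-dimensional space
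\[
\bigoplus_{a\ge0}\,(J^aF/J^{a+1}F)\otimes_{\Sym(\fp)}\C_e .
\]
It is a finite sum of characters in $k$ times rational powers of $z$, and it is zero if $e\notin\supp F$. The character $\chi_F(\cdot,1)$ is the \emph{isotropy representation} of $F$ at $e$. It is additive in $F$ and does not need the grading \cite{VOG}.

\noindent Suppose that $\Pi$ has finite length and that $F=\gr\Pi$, for a $\K$-stable good filtration, is supported in $\overline\O$. The isotropy representation at $e_i$ is then defined and independent of the filtration. This is $\chi_i$.

\begin{lemme}\label{Fibre}
In the above situation, with $g=kz^h$,
\[
P_F(g,z)=\chi_F(k,z)\det(1-z^2g\,|\,\fp^e).
\]
\end{lemme}

\begin{proof}
Take a finite graded equivariant resolution of $F$ by modules $\Sym(\fp)\otimes V_j$. Then $P_F=\sum(-1)^j\ch_zV_j$. Tensoring with $\C_e$, we see that $P_F(g,z)$ is the alternating trace of $(g,z)$ on $\Tor_*(F,\C_e)$. Near $e$, the module $F$ is killed by a power of $J$, and each $J^aF/J^{a+1}F$ is a vector bundle on the smooth variety $\K_\C e$. The $\Tor_j$ of such a bundle is its fibre tensored with the $j$-th exterior power of the conormal space. The conormal space is the orthogonal of $[\fk,e]$ in $\fp$, that is $\fp^e$, and $(g,z)$ acts on it by $z^2\Ad(g)$.
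\end{proof}

\noindent The same definitions and the same lemma apply to $\G_\C$-equivariant $\Sym(\fg)$-modules, with $\fg$, $\fg^e$ and $\U$ in place of $\fp$, $\fp^e$ and $\K$.

\noindent Let $\mathscr N$ be the nilpotent cone of $\fg$. For each nilpotent orbit $\O'$ and each irreducible representation $\tau$ of the corresponding group $\R'$, choose a finitely generated graded $\G_\C$-equivariant $\C[\overline{\O'}]$-module $F_{\O',\tau}$ with $\chi(s,z)=\tau(s)$. By induction on the support, these modules span over $\mathbb Z[z^{\pm1}]$ the Grothendieck group of graded equivariant modules supported in $\mathscr N$. In the same way, an ungraded equivariant module $F$ supported in $\overline\O$ can be written
\begin{equation}\label{Devissage}
[F]=\sum_{\O'\subseteq\overline\O}\sum_\tau b_{\O',\tau}[F_{\O',\tau}],\qquad\text{with }\sum_\tau b_{\O,\tau}\,\tau=\chi_F .
\end{equation}
We write $[F:V]$ for the multiplicity in $F$ of an irreducible representation $V$ of $\G_\C$. We need the following known theorem.

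\begin{theo}[{\cite{ACH,AV}; see also \cite[Theorem B]{MPVZ}}]\label{Independence}
The $[F_{\O',\tau}]$ form a basis of the Grothendieck group of $\G_\C$-equivariant coherent sheaves on $\mathscr N$, and an element of this group is determined by its $\G_\C$-multiplicities. In particular, the functions $V\mapsto[F_{\O',\tau}:V]$ are linearly independent.
\end{theo}

\section{Unipotent ideals}\label{SecIdeals}

\noindent By a \emph{bimodule} we mean a Harish-Chandra $\mathscr U(\fg)$-bimodule of finite length whose adjoint action integrates to $\G_\C$. If $\gr\B$ is supported in $\overline\O$, its isotropy representation is a representation $\chi_\B$ of $\R$.

\begin{defn}
A maximal ideal $I$ of $\mathscr U(\fg)$, with associated variety $\overline\O$, is \emph{of orbit type} if every simple bimodule $\B$ annihilated on both sides by $I$ satisfies
\begin{equation}\label{OrbitType}
\dim\B^{\G_\C}=\dim\chi_\B^{\,\R}.
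\end{equation}
\end{defn}

\begin{prop}\label{Examples}
The following ideals are of orbit type:
\begin{enumerate}
\item the unipotent ideals of \cite{LMBM}, and in particular the special unipotent ideals;
\item the maximal ideals $I$ such that $\gr(\mathscr U(\fg)/I)$ has multiplicity one along $\O$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Unipotent ideals are maximal, by \cite{LMBM} for the linear classical groups and by \cite{MBM} in the remaining cases. Let $\widetilde\O$ be the maximal cover of $\O$ which defines $I$, let $\mathscr A$ be the canonical quantization of $\C[\widetilde\O]$, and let $\Gamma={\rm Aut}(\widetilde\O/\O)$. By \cite[Section 6.6]{LMBM}, every simple bimodule annihilated on both sides by $I$ is of the form $(\mathscr A\otimes\tau)^\Gamma$, with $\tau$ an irreducible representation of $\Gamma$. Its associated graded is $(\C[\widetilde\O]\otimes\tau)^\Gamma$. This is the space of all sections of a homogeneous vector bundle on $\O$, and the stabilizer of $e$ acts on the fibre through its component group. The group $\R$ meets every component of the stabilizer. So \eqref{OrbitType} is Frobenius reciprocity.

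(2) We use Losev's functor $\B\mapsto\B_\dagger$ to $\R_\C$-equivariant bimodules over the finite $W$-algebra \cite[Theorem 1.3.1]{LOS}. It is exact and monoidal, and it is fully faithful modulo the bimodules supported in the boundary of $\O$. As a representation of $\R$, the space $\B_\dagger$ is $\chi_\B$, because $\gr\B_\dagger$ is the restriction of $\gr\B$ to the Slodowy slice.

By hypothesis $(\mathscr U(\fg)/I)_\dagger=\C$, so both sides of \eqref{OrbitType} equal $1$ for $\B=\mathscr U(\fg)/I$. Let $\B$ be another simple bimodule annihilated on both sides by $I$. A non-zero vector of $\B^{\G_\C}$ would give a non-zero morphism $\mathscr U(\fg)/I\to\B$. A non-zero vector of $\B_\dagger^{\R}$ would give a non-zero morphism $(\mathscr U(\fg)/I)_\dagger\to\B_\dagger$. The two bimodules are simple, not isomorphic, and have support $\overline\O$, so neither morphism exists. Both sides of \eqref{OrbitType} are therefore $0$.
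\end{proof}

\section{Dirac induction and the centralizer of a triple}\label{SecDirac}

\noindent Let $h\in\fh$ be the middle element of a compact triple. Let $\L$ and $\K^h$ be its centralizers in $\U$ and $\K$; both are connected. Let $c$ be the largest eigenvalue of $h$ on $S^+\oplus S^-$, and put $S_h=S_h^+-S_h^-$. As virtual representations of $\K^h$,
\begin{equation}\label{Spin}
S=S_h\,\Lambda(\fp_{<0}),\qquad S_hS_h^*=\Lambda(\fp_0).
\end{equation}
Let $A$ be a virtual representation of $\K^h$ such that $\Z$ acts trivially on $AS_h$. Then $\Ind_{\K^h}^\L(AS_h)$ is a finite sum, the index of a twisted Dirac operator on $\L/\Ad(\K^h)$ \cite{BOT}. The Weyl integration formula and \eqref{Spin} give, for $t$ regular in the maximal torus,
\begin{equation}\label{WeylSum}
\Ind_{\K^h}^\L(AS_h)(t)=\sum_{w\in\W_{\K^h}\backslash\W_\L}\frac{A}{S_h^*}(wt).
\end{equation}
For $h=0$, this is a formula for $\Ind_\K^\U(AS)$.

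\begin{lemme}\label{ZeroSet}
Let $(e,h,f)$ be a compact triple with $h\in\fh$, and let $A$ be as above. If $\Ad(\L)e\cap\fp=\emptyset$, the restriction to $\R$ of $\Ind_{\K^h}^\L(AS_h\Lambda(\fk_{-2}))$ is zero. If $e\in\fp$, and $\R_\K$ is the centralizer of the triple in $\K$, then
\[
\Res_\R\Ind_{\K^h}^\L\left(AS_h\Lambda(\fk_{-2})\right)=\Ind_{\R_\K}^\R(AS_h).
\]
The right-hand side is a finite sum for every virtual representation $A$ of $\R_\K$.
\end{lemme}

\begin{proof}
Let $M=\L/\Ad(\K^h)$. Its tangent space at the base point is $\fp_0\cap\fu$. Clifford multiplication by a non-zero vector of this space is an isomorphism $S_h^+\to S_h^-$. After tensoring with $A$, it defines a homogeneous elliptic symbol $a\in K_\L(TM)$. The index of a homogeneous symbol is the formal difference of the two induced representations, since their isotypic components are finite-dimensional. Let $\mathscr K$ be the homogeneous bundle on $M$ with fibre $\fk_2$. As $\fk_{-2}=\fk_2^*$, we have to compute the $\R$-equivariant index of $a\cdot\Lambda(\mathscr K^*)$.

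Taking the $\fk_2$-component of $\Ad(l)^{-1}e$, for $l\in\L$, defines an $\R$-invariant section $v$ of $\mathscr K$. The Koszul complex of $v$ represents $\Lambda(\mathscr K^*)$ and is exact outside the zero set $Y$ of $v$. If $\Ad(\L)e\cap\fp=\emptyset$, then $Y$ is empty and the index is zero.

Assume now that $e\in\fp$. We first show that $Y=\R/\Ad(\R_\K)$. Let $l\in\L$ be such that $e'=\Ad(l)^{-1}e\in\fp$, and put $f'=\Ad(l)^{-1}f=-\sigma(e')$. The triple $(e',h,f')$ is normal. By (T2), it is the image of $(e,h,f)$ under an element of $\K^h_\C$. This element acts as $\Ad(k)\exp(\ad X)$, with $k\in\K^h$, $X\in\fk_0$ and $\sigma(X)=-X$. Applying $\sigma$ to $\Ad(k)\exp(\ad X)e=e'$, we get
\[
\Ad(k)\exp(-\ad X)f=f'=\Ad(k)\exp(\ad X)f .
\]
Since $\ad X$ is diagonalizable with real eigenvalues, $[X,f]=0$, and then $[X,e]=0$. Hence $\Ad(k)e=e'$ and $l\Ad(k)\in\R$, as required.

At the base point, the differential of $v$ is $X\mapsto-[X,e]$. The map $\ad e:\fp_0\to\fk_2$ is onto, and its kernel is the complexified tangent space of $Y$. So $dv$ identifies $N\otimes\C$ with $\mathscr K|_Y$, where $N$ is the real normal bundle of $Y$.

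Take an invariant tubular neighbourhood of $Y$. Write its tangent vectors as $(y,\xi,x,\eta)$, with $\xi\in T_yY$, a base coordinate $x\in N_y$ and a fibre coordinate $\eta\in N_y$. We may deform $v$ to its linearization without creating new zeros. Then $a\cdot\Lambda(\mathscr K^*)$ is represented by $a(\xi,\eta)\,\kappa(x)$, where $\kappa$ is the Thom class of $N\otimes\C$. Consider the family
\[
a\left(\xi,(1-u)\eta\right)\,\kappa(x+iu\eta)\qquad(0\le u\le1).
\]
For every $u$ it is exact outside the compact set $\{\xi=x=\eta=0\}$. At $u=1$ it is, by definition, the direct image $i_!(a|_{TY})$ under the inclusion $i:Y\to M$. The map $i_!$ preserves the index \cite{AS68}. Finally, $a|_{TY}$ is a homogeneous elliptic symbol on $\R/\Ad(\R_\K)$, so its index is $\Ind_{\R_\K}^\R(AS_h)$. This last symbol makes sense for any virtual representation $A$ of $\R_\K$, which gives the finiteness.
\end{proof}

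\noindent We now fix a finitely generated graded $\K_\C$-equivariant $\Sym(\fp)$-module $F$ supported in $\overline\O$. Let $\chi_i$ be its isotropy representations and define $\Xi_i$ by \eqref{Xi}. Let $E$ be an irreducible representation of $\K$ such that $\Z$ acts trivially on $F\otimes S\otimes E^*$. We put
\begin{equation}\label{DefQ}
Q=\Ind_\K^\U\left(P_F\,\det(1-z^2\,\cdot\,|\,\fk)\,E^*S\right).
\end{equation}
It is a Laurent polynomial in $z$ whose coefficients are virtual characters of $\U$.

\begin{prop}\label{Evaluation}
Let $(e,h,f)$ be a compact triple with $e$ in a nilpotent orbit $\O'$, and let $s\in\U$ centralize it.
\begin{enumerate}
\item If $\O'\not\subseteq\overline\O$, then $Q(sz^h,z)=0$.
\item If $\O'=\O$, then $Q(sz^h,z)=\det(1-z^2sz^h\,|\,\fg^e)\,\mathscr V_z(s)$. Here $\mathscr V_z$ is a finite sum of virtual characters of $\R$ times powers of $z$, and
\[
\mathscr V_1=\sum_{i=1}^r\Ind_{\R_i}^\R(\Xi_i\,E^*).
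\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $h\in\fh$. Choose representatives $h_j=w_jh$ of the $\W_\K$-orbits in $\W h$, and lift $w_j$ to $u_j\in\U$. Let $\L_j$ be the centralizer of $h_j$ in $\U$.

Apply \eqref{WeylSum} to \eqref{DefQ} at the point $lz^h$, where $0<z<1$ and $l$ is an element of the maximal torus which is regular in $\L$. Group the cosets $\W_\K w$ according to the $\W_\K$-orbit of $wh$. Those which correspond to $h_j$ are represented by the elements $w'w_j$, with $w'\in\W_{\K^{h_j}}\backslash\W_{\L_j}$. For $k\in\K^{h_j}$ and $g=kz^{h_j}$, formula \eqref{Spin} gives
\[
S^*(g)=z^{-c_j}S^*_{h_j}(k)\det(1-g\,|\,\fp_{>0}),
\]
where the eigenspaces and the number $c_j$ refer to $h_j$. Put
\begin{equation}\label{DefA}
A_j(k)=z^{c_j}\,P_F(g,z)\,E^*(g)\,\frac{\prod_{n\ne-2}\det(1-z^{n+2}k\,|\,\fk_n)}{\det(1-g\,|\,\fp_{>0})}.
\end{equation}
We expand $A_j$ as a Laurent series in a root of $z$. Its coefficients are virtual characters of $\K^{h_j}$. The factor of $\det(1-z^2g\,|\,\fk)$ omitted from \eqref{DefA} is $\Lambda(\fk_{-2})(k)$. Applying \eqref{WeylSum} to each $\L_j$, coefficient by coefficient, we obtain
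\begin{equation}\label{Levi}
Q(lz^h,z)=\sum_j\Ind_{\K^{h_j}}^{\L_j}\left(A_jS_{h_j}\Lambda(\fk_{-2})\right)(u_jlu_j^{-1}).
\end{equation}
The coefficients on both sides are continuous class functions of $l\in\L$. So \eqref{Levi} holds for all $l\in\L$, and $u_j$ may be replaced by any element of $\L_ju_j$.

Take $l=s$ and apply Lemma \ref{ZeroSet}. The $j$-th term vanishes unless $u_j$ can be chosen with $e_j=\Ad(u_j)e\in\fp$. By (T1) and (T2), the remaining indices correspond bijectively to the $\K_\C$-orbits in $\O'\cap\fp$. For such an index, the term is $\Ind_{\R_j}^{\R}(A_jS_{h_j})(s)$, where $\R$ and $\R_j$ are the centralizers of the two triples in $\U$ and $\K$. It thus suffices to know $A_j(k)$ for $k\in\R_j$.

In case (1), $e_j\notin\supp F$. So $P_F(g,z)=0$ by Lemma \ref{Fibre}, and we are done.

In case (2), Lemma \ref{Fibre} gives $P_F(g,z)=\chi_F(k,z)\det(1-z^2g\,|\,\fp^{e_j})$. For $n\ge-1$, the map $\ad e_j$ gives an exact sequence of $\R_j$-modules
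\[
0\to\fk^{e_j}\cap\fk_n\to\fk_n\to\fp_{n+2}\to0 .
\]
Since $\fk^{e_j}\subseteq\fk_{\ge0}$, it follows that
\[
\prod_{n\ge-1}\det(1-z^{n+2}k\,|\,\fk_n)=\det(1-z^2g\,|\,\fk^{e_j})\,\det(1-g\,|\,\fp_{>0}).
\]
The denominator of \eqref{DefA} cancels, and we are left with
\[
A_j(k)=\det(1-z^2g\,|\,\fg^{e_j})\cdot z^{c_j}\,\chi_F(k,z)\,E^*(g)\,\det(1-z^2g\,|\,\fk_{\le-3}).
\]
The first factor is the restriction to $\R_j$ of the class function $s\mapsto\det(1-z^2sz^h\,|\,\fg^e)$ on $\R$, so it comes out of the induction. The rest is a finite sum of powers of $z$ times virtual characters of $\R_j$. At $z=1$, its product with $S_{h_j}$ is $\Xi_jE^*$. The finiteness in Lemma \ref{ZeroSet} completes the proof.
\end{proof}

\section{From Harish-Chandra modules to bimodules}\label{SecBimodule}

\noindent In this section, $\Pi$ is a $(\fg,\K)$-module of finite length on which $\Z$ acts by a character. We assume that it is annihilated by a primitive ideal $I$ with associated variety $\overline\O$. The ideal $I$ is otherwise arbitrary. We fix $E=E_\mu$ such that $\Z$ acts trivially on $\Pi\otimes S\otimes E^*$. We are interested in the virtual bimodules $\B$ which satisfy
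\begin{equation}\label{Types}
[\B:V]=\langle\Pi\otimes S,E\otimes V\rangle_\K\qquad\text{for all irreducible representations $V$ of $\G_\C$.}
\end{equation}

\begin{prop}\label{Existence}
There is an integral combination $\B$ of simple bimodules which satisfies \eqref{Types}, and whose terms are annihilated by $I$ on the left and have infinitesimal character $\mu$ on the right.
\end{prop}

\begin{proof}
Let $\fb=\fh\oplus\fn$ be the Borel subalgebra defined by $\Phi^+$, let $d=\dim\fn$, and let $\H_\C$ be the maximal torus of $\G_\C$ with Lie algebra $\fh$. The Verma module $\mathscr M=\mathscr U(\fg)\otimes_{\mathscr U(\fb)}\C_{-\mu-\rho}$ has infinitesimal character $-\mu$. By the hypothesis on $\Z$, the weights of the diagonal action of $\fh$ on $\Pi\boxtimes\mathscr M$ lie in the root lattice. So $\Pi\boxtimes\mathscr M$ is a $(\fg\oplus\fg,\H_\C)$-module. Apply to it the derived Zuckerman functors from $\H_\C$ to the diagonal $\G_\C$ (see \cite{KV}):
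\[
\B^i=H^i\left(\fg,\H_\C;\C[\G_\C]\otimes(\Pi\boxtimes\mathscr M)\right).
\]
An element $X$ of $\mathscr U(\fg\oplus\fg)$ acts on functions on $\G_\C$ by $(X\varphi)(g)=(\Ad(g)X)\varphi(g)$. Two-sided ideals are stable under $\G_\C$. Hence $\B^i$ is annihilated by $I$ in the first factor and has infinitesimal character $-\mu$ in the second one. When the second action is turned into a right action, this character becomes $\mu$.

Put $\Pi'=V^*\otimes\Pi$. Poincar\'e duality, the tensor identity and Shapiro's lemma give
\begin{equation}\label{Shapiro}
\Hom_{\G_\C}(V,\B^i)=H^i(\fg,\H_\C;\Pi'\otimes\mathscr M)=H_{2d-i}(\fg,\H_\C;\Pi'\otimes\mathscr M)=H_{2d-i}(\fn,\Pi')_{\mu+\rho}.
\end{equation}
The Hochschild--Serre spectral sequence for $\fn\cap\fk\subseteq\fn$, and a filtration of $\bigwedge(\fn\cap\fp)$ by weights, show that $H_*(\fn,\Pi')$ arises from $H_*(\fn\cap\fk,\Pi')\otimes\bigwedge(\fn\cap\fp)$ by cancelling terms of equal weight in consecutive degrees. By Kostant's theorem, a given weight occurs in the $(\fn\cap\fk)$-homology of at most one irreducible representation of $\K$. Since $\Pi'$ is admissible, \eqref{Shapiro} is finite-dimensional. Moreover, by Weyl's formula for $\K$,
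\[
\sum_j(-1)^j\ch H_j(\fn,\Pi')=(-1)^d\,t^\rho\sum_\nu m_\nu(\Pi')\sum_{w\in\W_\K}\varepsilon(w)t^{w\nu}.
\]
The coefficient of $t^{\mu+\rho}$ is $(-1)^dm_\mu(\Pi')=(-1)^d\langle\Pi\otimes S,E\otimes V\rangle_\K$.

Each $\B^i$ is admissible and has an infinitesimal character, so it has finite length. The class $\B=(-1)^d\sum_i(-1)^i[\B^i]$ has the required properties.
\end{proof}

\begin{theo}\label{Transfer}
Let $\B$ be an integral combination of bimodules supported in $\overline\O$ which satisfies \eqref{Types}. Then its isotropy representation is
\[
\chi_\B=\sum_{i=1}^r\Ind_{\R_i}^\R(\Xi_i\,E^*).
\]
\end{theo}

\begin{proof}
Let $F=\gr\Pi$, with the degrees doubled, and put
\[
\Psi=\sum_nz^n\Ind_\K^\U(F_nE^*S).
\]
The multiplicity of $V$ in $\Psi$ is $\sum_nz^n\langle F_nS,E\otimes V\rangle_\K$. It is a Laurent polynomial because $\Pi$ is admissible, and its value at $z=1$ is $[\B:V]$.

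Induction commutes with multiplication by characters of $\U$. So $\det(1-z^2\cdot|\,\fg)\,\Psi=Q$, with $Q$ as in \eqref{DefQ}. By Kostant's theorem, $\ch_z\C[\mathscr N]=\prod_j(1-z^{2d_j})/\det(1-z^2\cdot|\,\fg)$, where the $d_j$ are the degrees of $\W$. Thus $\prod_j(1-z^{2d_j})\,\Psi$ is the graded character of the virtual module $Q\otimes\C[\mathscr N]$. We can therefore write, as finite sums with coefficients in $\mathbb Q(z)$,
\begin{equation}\label{Expansion}
\Psi=\sum_{\O',\tau}a_{\O',\tau}(z)\ch_zF_{\O',\tau},\qquad Q=\sum_{\O',\tau}a_{\O',\tau}(z)P_{F_{\O',\tau}}.
\end{equation}

The coefficients have no pole at $z=1$. Otherwise, let $n>0$ be the highest order of a pole. Take the multiplicity of $V$ in the first equality, multiply by $(1-z)^n$ and set $z=1$. This gives a non-trivial linear relation between the functions $V\mapsto[F_{\O',\tau}:V]$, contrary to Theorem \ref{Independence}.

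Suppose that an orbit not contained in $\overline\O$ occurs in \eqref{Expansion}. Choose such an orbit $\O'$, maximal for the closure order, with compact triple $(e',h',f')$. Evaluate the second equality at $(sz^{h'},z)$, for $s\in\R'$. By Lemma \ref{Fibre} for $\G_\C$, the other orbits do not contribute, and
\[
Q(sz^{h'},z)=\det(1-z^2sz^{h'}\,|\,\fg^{e'})\sum_\tau a_{\O',\tau}(z)\,\tau(s).
\]
For $0<z<1$ the determinant is non-zero, since the eigenvalues of $h'$ on $\fg^{e'}$ are non-negative. By Proposition \ref{Evaluation}(1), all the $a_{\O',\tau}$ vanish, which is a contradiction. So only orbits in $\overline\O$ occur. The same evaluation for $\O$, with Proposition \ref{Evaluation}(2), now gives
\begin{equation}\label{TopTerm}
\sum_\tau a_{\O,\tau}(z)\,\tau=\mathscr V_z .
\end{equation}

Finally, expand $[\gr\B]$ as in \eqref{Devissage}. Setting $z=1$ in \eqref{Expansion}, we obtain for every $V$
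\[
\sum a_{\O',\tau}(1)\,[F_{\O',\tau}:V]=[\B:V]=\sum b_{\O',\tau}\,[F_{\O',\tau}:V].
\]
By Theorem \ref{Independence}, $b_{\O,\tau}=a_{\O,\tau}(1)$. Then \eqref{TopTerm} gives $\chi_\B=\mathscr V_1$.
\end{proof}

\section{Character formula for unipotent representations}\label{SecFormula}

\begin{theo}\label{Main}
Let $I$ be an ideal of orbit type, for instance any unipotent ideal. Let $\lambda$ be its infinitesimal character and $\overline\O$ its associated variety. Let $\Pi$ be a $(\fg,\K)$-module of finite length annihilated by $I$, with isotropy representations $\chi_1,\ldots,\chi_r$. Then, for $t\in\H^{\rm reg}$,
\begin{equation}\label{Formula}
\Theta_\Pi(t)=\frac1{\Delta(t)}\sum_\mu\left(\sum_{i=1}^r\int_{\R_i}\chi_i(k)\,S_{h_i}(k)\,\det\left(1-k\,|\,\fk_{\le-3}(h_i)\right)\overline{E_\mu(k)}\,dk\right)\sum_{w\in\W_\K}\varepsilon(w)\,t^{w\mu}.
\end{equation}
Here $\mu$ runs over the elements of $\W\lambda$ such that $\mu-\rho_\fk$ is the highest weight of a representation $E_\mu$ of $\K$, and $dk$ is the Haar measure of total mass one.
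\end{theo}

\begin{proof}
By \eqref{Shape}, we have to prove that $m_\mu(\Pi)=\sum_i\langle\Xi_i,E_\mu\rangle_{\R_i}$ for $\mu\in\W\lambda$. Both sides are additive in $\Pi$, so we may assume that $\Z$ acts on $\Pi$ by a character. If $\Z$ does not act trivially on $\Pi\otimes S\otimes E_\mu^*$, both sides are zero, since $\Z\subseteq\R_i$. Otherwise, let $\B$ be the virtual bimodule of Proposition \ref{Existence}. Taking $V$ trivial in \eqref{Types}, we get
\[
m_\mu(\Pi)=\dim\B^{\G_\C}.
\]

Let $\B'$ be a simple term of $\B$. Its left annihilator is $I$, because $I$ is maximal. Its right annihilator $I'$ is primitive, with the same associated variety $\overline\O$. Since $\mu\in\W\lambda$, the infinitesimal character of $I'$ is $\lambda$. There is only one maximal ideal with this infinitesimal character, so $I'\subseteq I$. A strict inclusion of prime ideals lowers the dimension of the associated variety \cite{BK}, hence $I'=I$.

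Thus \eqref{OrbitType} applies to every term of $\B$. By Theorem \ref{Transfer},
\[
m_\mu(\Pi)=\langle\chi_\B,1\rangle_\R=\sum_i\langle\Xi_iE_\mu^*,1\rangle_{\R_i}=\sum_i\langle\Xi_i,E_\mu\rangle_{\R_i}.\qedhere
\]
\end{proof}

\noindent A representation is called \emph{elliptic} if its character is not identically zero on $\H^{\rm reg}$. For unipotent representations, this can be decided without knowing $\lambda$.

\begin{coro}\label{Elliptic}
Let $\Pi$ be irreducible. If $\sum_i\Ind_{\R_i}^\K\Xi_i\ne0$, then $\Pi$ is elliptic. If $\Pi$ is unipotent, the converse holds.
\end{coro}

\begin{proof}
The converse follows at once from Theorem \ref{Main}. Suppose that $\Pi$ is not elliptic. Then all the $m_\nu(\Pi)$ vanish, so $\B=0$ satisfies \eqref{Types} for every $E$ considered in section \ref{SecBimodule}. Theorem \ref{Transfer} gives $\sum_i\Ind_{\R_i}^\R(\Xi_iE^*)=0$. Taking $\R$-invariants, we get $\sum_i\langle\Xi_i,E\rangle_{\R_i}=0$. For the other $E$, this sum is zero because of the action of $\Z$.
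\end{proof}

\begin{coro}
If $\Pi$ is unipotent and elliptic, then for some $i$ with $\chi_i\ne0$, the group $\R_i$ contains an element which fixes no non-zero vector of $\fp_0(h_i)\oplus\fk_{\ge3}(h_i)$.
\end{coro}

\begin{proof}
Some $\Xi_i$ is non-zero. By \eqref{Spin}, for $k\in\R_i$,
\[
|\Xi_i(k)|^2=|\chi_i(k)|^2\,\det(1-k\,|\,\fp_0)\,\left|\det(1-k\,|\,\fk_{\ge3})\right|^2.\qedhere
\]
\end{proof}

\appendix

\section{Two examples for Theorem \ref{Main}}

\subsection{The dual pair $({\rm O}(k),{\rm Sp}(2n,\mathbb R))$, $1\le k<n$}

\noindent Let $\Pi$ be the theta lift of the trivial representation of ${\rm O}(k)$, so that $\K$ is a finite cover of $\U(n)$. The annihilator of $\Pi$ is maximal and of multiplicity one (see \cite{LS}), and $\lambda=(\frac k2-1,\ldots,\frac k2-n)$. We take $\Phi^+_\fp=\{\epsilon_a+\epsilon_b:a\le b\}$. The module $\gr\Pi$ is $\det^{k/2}$ times the ring of functions on the symmetric matrices of rank at most $k$. So only one orbit contributes, with $h_1=-(1,\ldots,1,0,\ldots,0)$ having $k$ non-zero entries. The group $\R_1$ is the preimage of ${\rm O}(k)\times\U(n-k)$, and $\chi_1=\det^{k/2}$.

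\noindent Here $\fk_{\le-3}=0$. Let $S_{n-k}$ be the spin difference for ${\rm Sp}(2n-2k,\mathbb R)$, and $\det_k$, $\det_{n-k}$ the determinants of the two blocks. Then
\[
S_{h_1}=(-1)^{kn-k(k-1)/2}\,{\det}_k^{-(n+1)/2}\,{\det}_{n-k}^{-k/2}\,S_{n-k}.
\]
The coefficients studied in \cite{ENR,HPP,MER} are therefore the branching multiplicities
\[
m_\mu(\Pi)=(-1)^{kn-k(k-1)/2}\left\langle{\det}_k^{(k-n-1)/2}\otimes S_{n-k},\,E_\mu\right\rangle_{\R_1}\qquad(\mu\in\W\lambda).
\]
For $k=1$ and $n=2$, we find the Dirac index $\det-\det^{-1}$. This agrees with the product of $S$ and the character $(t_1t_2)^{1/2}(1+t_1t_2)/(1-t_1^2)(1-t_2^2)$ of the even metaplectic representation.

\subsection{The eight-dimensional orbit of ${\rm G}_2$}

\noindent Let $\G$ be the double cover of the split group ${\rm G}_2$, with $\K={\rm SU}(2)\times{\rm SU}(2)$. We take $\Phi^+_\fk=\{(2,0),(0,2)\}$ and $\Phi^+_\fp=\{(1,\pm1),(1,\pm3)\}$. The unipotent ideal of the eight-dimensional orbit has $\lambda=\rho/2$. The only parameter occurring in \eqref{Formula} is $\mu=(1,2)$, for which $E_\mu$ has highest weight $(0,1)$.

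\noindent There is one orbit $\O_1$, that of a root vector for $(1,1)$, and $h_1$ takes the value $(3a+b)/2$ on the weight $(a,b)$. The group $\R_1$ is a circle, on which $(a,b)$ restricts to $x^{a-b}$. We find
\[
S_{h_1}=x^2-x^{-2},\qquad\Lambda(\fk_{\le-3})=1-x^{-2},\qquad E_\mu=x+x^{-1}.
\]
Let $\Pi$ be a unipotent representation whose isotropy representation is the half-form character $\chi_1=x$ prescribed by the orbit method. Then $\Xi_1=x^3-x-x^{-1}+x^{-3}$, and
\[
\Delta(t)\,\Theta_\Pi(t)=-2\sum_{w\in\W_\K}\varepsilon(w)\,t^{w(1,2)}.
\]
The boundary of $\O_1$ has codimension one. The space of all sections of the half-form bundle on $\O_1$ has the $\K$-types $(a,b)$ with $b-a$ odd and positive, and using it in place of $\Pi$ would give the coefficient $0$ instead of $-2$. So \eqref{Formula} remains valid in cases where the $\K$-types are not induced from the isotropy representation.

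\end{document}
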